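\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defprop}{Definition \& Proposition}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Hy}{\mathbb{H}}
\newcommand*{\ga}{\mathfrak{a}}
\newcommand*{\gb}{\mathfrak{b}}
\newcommand*{\gc}{\mathfrak{c}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf Characters of Lattices in $SO(n,1)$\\ without Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A congruence lattice in $SO(n,1)$ has as many Maass cusp forms as Weyl's law allows. For every $n\geq3$ and every commensurability class of non-uniform arithmetic lattices, we construct congruence groups which have no cusp form at all after a generic twist by a unitary character leaving one cusp open. So the Roelcke--Selberg conjecture with characters is false in every dimension $n\geq 3$.
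\end{abstract}

\section{Introduction}

Let $\Gamma$ be a non-uniform lattice acting on the hyperbolic space $\Hy^n$, let $\chi$ be a unitary character of $\Gamma$, and put $\rho=(n-1)/2$. A cusp is called \emph{open} if $\chi$ is trivial on its stabilizer. When there is an open cusp, the Laplacian on $L^2(\Gamma\backslash\Hy^n,\chi)$ has continuous spectrum $[\rho^2,\infty)$. All but finitely many eigenvalues are embedded in this half-line and belong to cusp forms. Whether such eigenvalues exist is a basic question of the theory.

For congruence groups they do. Weyl's law for cusp forms was proved by Selberg \cite{Se1} for $n=2$ and by Reznikov \cite{R} in real rank one; see \cite{LV} for higher rank. The expectation that every pair $(\Gamma,\chi)$ has infinitely many eigenvalues is known as the Roelcke--Selberg conjecture. Its history for $n=2$ is told in \cite{PR2}, and a multidimensional variant is the subject of \cite{V}.

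\bigskip
Phillips and Sarnak were led to expect the opposite. For $n=2$ they showed that cusp forms can dissolve when the group \cite{PS1} or the character \cite{PS2} is deformed, and they conjectured that a generic surface has only finitely many eigenvalues. Wolpert \cite{W} and Luo \cite{Lu} proved that Weyl's law fails generically in certain families, under hypotheses on eigenvalue multiplicities. Petridis and Risager \cite{PR1} gave dissolving criteria of every order. Unconditional results were obtained by Colin de Verdi\`ere \cite{CdV} for generic metrics of variable curvature, and by Hillairet and Judge \cite{HJ} for the Neumann problem on generic hyperbolic triangles with one cusp. In these two results the generic space does not come from a lattice.

For $n\geq3$ the group cannot be deformed, by Mostow--Prasad rigidity, but the character can. We know of no pair $(\Gamma,\chi)$ in the literature, in any of these dimensions, for which the number of eigenvalues has been shown to be finite. Our result is the following.

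\bigskip
\noindent
{\bf Theorem}
{\it Let $n\geq3$. Every commensurability class of non-uniform arithmetic lattices in $SO^\circ(n,1)$ contains infinitely many torsion-free congruence groups $\Gamma$ with a cusp $\ga$ having the following property. Let $\mathbb T$ be the identity component of the group of unitary characters for which $\ga$ is open. Then, for all $\chi\in\mathbb T$ outside a meagre set of Haar measure zero,}

\noindent
(1) {\it there is no cusp form for $(\Gamma,\chi)$;}

\noindent
(2) {\it the Laplacian on $L^2(\Gamma\backslash\Hy^n,\chi)$ has only finitely many eigenvalues, and none of them lies in $[\rho^2,\infty)$.}

\bigskip
The torus $\mathbb T$ contains the trivial character, where Weyl's law holds. The groups are explicit, and nothing is assumed about multiplicities or $L$-functions. The Theorem comes from a criterion which does not involve arithmeticity (Theorem \ref{crit}), and which also applies to infinitely many non-arithmetic link complements. We make no claim about any individual character. In particular, the untwisted problem for non-congruence lattices is not settled here.

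\bigskip
Here is the idea. At a second cusp $\gb$, a cusp form has a Fourier expansion with frequencies $m+\theta_\gb$, where $m$ runs over a lattice in $\R^{n-1}$ and $\theta_\gb$ records the character. By moving the character we can bring any chosen frequency to zero. The corresponding coefficient is a multiple of $y^\rho K_\nu(\kappa y)$ with $\kappa=2\pi|m+\theta_\gb|$. This function is built from two terms behaving like $\kappa^{\nu}$ and $\kappa^{-\nu}$, and so it branches at $\kappa=0$.

Now forget that this one coefficient decays, and keep only the vanishing of the constant term at $\ga$. We get a boundary value problem which is holomorphic across $\kappa=0$, and an Eisenstein series shows that it is not degenerate. A family of cusp forms cannot satisfy both descriptions unless the chosen coefficient is zero. Since $m$ was arbitrary, a generic character has no cusp form. We need $n\geq3$ because we go around the loci $\kappa=0$, which must have codimension at least two.

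Several ingredients are borrowed. The truncation of Fourier coefficients is due to Lax--Phillips \cite{LP} and Colin de Verdi\`ere \cite{CdV}. The behaviour of eigenvalues when a cusp opens was studied for $n=2$ by Selberg \cite{Se2}, Phillips--Sarnak \cite{PS2}, Bruggeman \cite{Br} and Bruggeman--Fraczek--Mayer \cite{BFM}. Analytic families of forms with a relaxed growth condition are a theme of \cite{Br}. Following a branch of cusp forms into a singular limit is the strategy of \cite{W, HJ}. Our characters come from Millson's totally geodesic hypersurfaces \cite{Mi}; for the homology of cusps in finite covers, see also \cite{MRS}.

\bigskip
Section 2 sets up the twisted Laplacians and their truncations. In Section 3 we state the criterion and construct groups which satisfy it. The criterion is proved in Sections 4, 5 and 6. A lemma on quadratic forms is postponed to Section 7.

\section{Twisted Laplacians}

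Throughout, $n\geq3$ and $\Gamma\subset SO^\circ(n,1)$ is a torsion-free non-uniform lattice whose cusp stabilizers consist of translations.

\subsection{Characters and Cusp Forms}

The manifold $M=\Gamma\backslash\Hy^n$ is the union of a compact part $M_0$ and finitely many ends
\[
C_\gc=(\R^{n-1}/\Lambda_\gc)\times(1,\infty),\qquad ds^2=y^{-2}(dx^2+dy^2).
\]
We scale the coordinates so that the ends remain embedded and disjoint for $y>1/2$. We identify $\Lambda_\gc$ with the stabilizer $\Gamma_\gc$ of a horoball $B_\gc$ above $C_\gc$.

For $\theta\in\mathrm{Hom}(\Gamma,\R)=H^1(M,\R)$ put $\chi_\theta=e^{2\pi i\theta}$, and define $\theta_\gc\in\R^{n-1}$ by $\theta(x)=\theta_\gc\cdot x$ for $x\in\Lambda_\gc$. Choose closed real $1$-forms $A_\theta$, linear in $\theta$, which represent $2\pi\theta$ and equal $2\pi\theta_\gc\cdot dx$ for $y>3/4$. Division by $\exp(i\int A_\theta)$ turns $\chi_\theta$-automorphic functions into functions on $M$. It turns the Laplacian into the operator $\Delta_\theta\geq0$ attached to the form
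\[
q_\theta(f,\phi)=\int_M\langle df+iA_\theta f,\,d\phi+iA_\theta\phi\rangle .
\]
As $M$ is complete, $\Delta_\theta$ is essentially self-adjoint on $C_c^\infty(M)$.

A \emph{mode} is a pair $p=(\gc,m)$ with $m$ in the dual lattice $\Lambda_\gc^*$. Let $f_p(y)$ be the Fourier coefficient of $f$ on $C_\gc$ with respect to the $L^2$-normalized exponential $e^{2\pi im\cdot x}$, and put
\[
\kappa_p=\kappa_p(\theta)=2\pi|m+\theta_\gc|.
\]
The ends contribute to $q_\theta(f,f)$ the sum
\begin{equation}\label{energy}
\sum_p\int_1^\infty\bigl(|f_p'|^2+\kappa_p^2|f_p|^2\bigr)\,y^{2-n}dy .
\end{equation}
If $\Delta_\theta f=\lambda f$, then
\begin{equation}\label{ode}
-y^2f_p''+(n-2)yf_p'+\kappa_p^2y^2f_p=\lambda f_p .
\end{equation}
Write $\lambda=\rho^2-\nu^2$. For $\kappa_p>0$, the solutions of \eqref{ode} in $L^2((1,\infty),y^{-n}dy)$ are the multiples of $y^\rho K_\nu(\kappa_py)$. For $\kappa_p=0$, the solutions are spanned by $y^{\rho\pm\nu}$, or by $y^\rho$ and $y^\rho\log y$ if $\nu=0$.

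A \emph{cusp form} for $\theta$ is a non-zero $L^2$-eigenfunction $f$ of $\Delta_\theta$ with $f_p=0$ whenever $\kappa_p=0$. By the above, every $L^2$-eigenfunction with $\lambda\geq\rho^2$ is a cusp form. It is standard that there are only finitely many eigenvalues below $\rho^2$. So part (2) of the Theorem follows from part (1).

\subsection{Eisenstein Series}

Suppose that two distinct cusps $\ga,\gb$ are open for $\chi_\theta$, and let $y_\gb$ be the height function of $B_\gb$. For $s>2\rho$ the series
\[
E(z,s)=\sum_{\gamma\in\Gamma_\gb\backslash\Gamma}\overline{\chi_\theta(\gamma)}\,y_\gb(\gamma z)^s
\]
converges absolutely to a $\chi_\theta$-automorphic eigenfunction with eigenvalue $s(2\rho-s)<0$. It is bounded apart from the term $y^s$ on $C_\gb$. By unfolding, its constant term at $\ga$ is a positive multiple of $D(s,\theta)\,y^{2\rho-s}$, where
\begin{equation}\label{dirichlet}
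D(s,\theta)=\sum_{\gamma\in\Gamma_\gb\backslash\Gamma/\Gamma_\ga}\overline{\chi_\theta(\gamma)}\,e^{-s\ell(\gamma)},
\qquad \ell(\gamma)=\mathrm{dist}(B_\gb,\gamma B_\ga).
\end{equation}
We shall not need any continuation in $s$.

\subsection{Truncation}

For a finite set $S$ of modes, let $\Pi_S$ be the operation which replaces $f_p(y)$ by $0$ for $y>1$ and $p\in S$. The result may jump along $y=1$. Integrals involving derivatives, including $q_\theta$, are therefore taken separately over $M_0$ and over the ends. Let $\cF_S$ be the completion of $\Pi_SC_c^\infty(M)$ for the norm
\[
\|u\|_{\cF}^2=\int_M\bigl(|du|^2+\hat y^2|u|^2\bigr),
\]
where $\hat y=y$ on the ends and $\hat y=1$ on $M_0$. For $p\in S$, the value $u_p(1)$ means the trace from $M_0$; it is a bounded functional on $\cF_S$. The forms $q_\theta$ are bounded on $\cF_S$ and depend polynomially on $\theta$. We write $(q_\theta-\lambda)(u,\phi)$ for $q_\theta(u,\phi)-\lambda\int_M u\bar\phi$.

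\begin{lem}\label{trunc}
Suppose that $\kappa_p(\theta)>0$ for all $p\notin S$.

\noindent
{\rm (1)} The form $q_\theta+1$ defines an equivalent norm on $\cF_S$, and the inclusion $\cF_S\to L^2(M)$ is compact.

\noindent
{\rm (2)} The map $f\mapsto\bigl(\Pi_Sf,(f_p'(1))_{p\in S}\bigr)$ is a bijection from the smooth solutions of $\Delta_\theta f=\lambda f$ with $\Pi_Sf\in L^2(M)$ onto the pairs $(u,\eta)\in\cF_S\oplus\C^S$ with
\begin{equation}\label{weak}
(q_\theta-\lambda)(u,\phi)=\sum_{p\in S}\eta_p\overline{\phi_p(1)}\qquad(\phi\in\cF_S).
\end{equation}
\end{lem}

\pf For $p=(\gc,m)\notin S$ we have $\kappa_p^2\asymp1+|m|^2$, so the equivalence of norms follows from \eqref{energy}. Compactness follows from Rellich's theorem, because $\hat y\to\infty$.

Suppose that $f\in H^1_{\rm loc}(M)$ and that the $f_p$ with $p\in S$ solve \eqref{ode} on $[1,\infty)$. Integration by parts gives, for $\phi\in C_c^\infty(M)$,
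\begin{equation}\label{green}
(q_\theta-\lambda)(f,\phi)=(q_\theta-\lambda)(\Pi_Sf,\Pi_S\phi)-\sum_{p\in S}f_p'(1+)\overline{\phi_p(1)} .
\end{equation}
Given $(u,\eta)$ satisfying \eqref{weak}, continue each $u_p$ with $p\in S$ to $y>1$ as the solution of \eqref{ode} with initial data $(u_p(1),\eta_p)$. By \eqref{green} the resulting $f$ is a weak solution, hence a smooth one. It is the only possible preimage of $(u,\eta)$.

Conversely, let $f$ be a solution with $\Pi_Sf\in L^2$. Cutting off its modes in $S$ smoothly above $y=2$ gives a function $f^0$ with $f^0,\Delta_\theta f^0\in L^2$. By essential self-adjointness, $f^0$ is a limit of test functions in the norm of $q_\theta+1$. Since $\Pi_S$ does not increase this norm, $\Pi_Sf=\Pi_Sf^0$ lies in $\cF_S$. Now \eqref{green} gives \eqref{weak}. \done

\section{Characters for $SO(n,1)$}

In this section we state the criterion and deduce the Theorem from it.

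\begin{defi}
Let $\ga,\gb$ be distinct cusps and $V=\{\theta\in H^1(M,\R):\theta_\ga=0\}$. The pair $(\ga,\gb)$ is \emph{admissible} if
\begin{enumerate}
\item[{\rm (i)}] for each cusp $\gc\neq\ga$, the map $V\to\R^{n-1}$, $\theta\mapsto\theta_\gc$, has rank at least two;
\item[{\rm (ii)}] for each cusp $\gc\neq\ga,\gb$, some $\theta\in V$ has $\theta_\gb=0$ and $\theta_\gc\neq0$;
\item[{\rm (iii)}] for each $m\in\Lambda_\gb^*$, there are $\theta\in V$ and $s>2\rho$ with $\theta_\gb=-m$ and $D(s,\theta)\neq0$.
\end{enumerate}
\end{defi}

\begin{thm}\label{crit}
If $(\ga,\gb)$ is admissible, then the set of $\theta\in V$ which have a cusp form is meagre and has Lebesgue measure zero.
\end{thm}

The map $\theta\mapsto\chi_\theta$ is the universal covering $V\to\mathbb T$. Granting Theorem \ref{crit}, it remains to find congruence groups with an admissible pair.

\subsection{The Groups $\Gamma_N$}

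Let $L$ be a positive definite even lattice of rank $n-1$. Form the orthogonal sum
\[
\cL=(\Z a\oplus\Z b)\oplus L,\qquad (a,a)=(b,b)=0,\quad (a,b)=-1 .
\]
We take for $\Hy^n$ the sheet $\{(z,z)=-1,\ (z,a)<0\}$ in $\cL\otimes\R$. Let $SO^\circ(\cL)$ be the group of isometries of $\cL$ of determinant one which preserve this sheet. Every non-uniform arithmetic lattice in $SO^\circ(n,1)$ arises from an isotropic rational quadratic form \cite{LM}. Up to conjugacy it is therefore commensurable with some $SO^\circ(\cL)$.

By a \emph{cusp vector} we mean a primitive isotropic $w\in\cL$ with $(z,w)<0$ on $\Hy^n$. The cusps of a subgroup of finite index are its orbits of cusp vectors. Let $\cL^*$ be the dual lattice and put
\[
\cM_w=\cL^*\cap w^\perp=\mathrm{Hom}(\cL/\Z w,\Z).
\]
Write $e\mapsto\bar e$ for the projection of $w^\perp$ to the Euclidean space $w^\perp/\R w$. The image $X_w$ of $\cM_w$ is a lattice in this space. The translations fixing $w$ are
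\[
n_w(\xi):z\mapsto z-(z,w)\xi+\bigl((z,\xi)-\tfrac12(\xi,\xi)(z,w)\bigr)w\qquad(\xi\in w^\perp/\R w).
\]
Accordingly we regard the restriction of a class $\theta$ to the cusp of $w$ as a vector $\theta_w\in w^\perp/\R w$.

For a unit $c$, let $h_c$ be the isometry with $a\mapsto ca$ and $b\mapsto c^{-1}b$ which is the identity on $L$.

\begin{defprop}
Let $N$ be a positive multiple of $24\det L$, and put
\[
\Gamma_N=\{\gamma\in SO^\circ(\cL):\gamma\equiv h_c \bmod N\ \text{for some}\ c\in(\Z/N\Z)^\times\}.
\]
Every element of the congruence group $\Gamma_N$ is congruent to $1$ modulo $24$. The group is torsion-free, and its cusp stabilizers consist of translations.
\end{defprop}

\pf Let $\gamma\equiv h_c$ with $c\in\Z$ prime to $N$. We compute the spinor norm $\mathrm{sn}(\gamma)\in\Q^\times/\Q^{\times2}$ at every place. It is positive because $SO^\circ(n,1)$ is connected. If $p\nmid N$, then $p$ is odd and $\cL\otimes\Z_p$ is unimodular, so $\mathrm{sn}(\gamma)$ has even valuation at $p$ \cite[92:5]{OM}.

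Let $p\mid N$. The $p$-adic isometry $k=h_c^{-1}\gamma$ is congruent to $1$ modulo $p$, and modulo $8$ if $p=2$. So it is the square of the isometry $\exp(\frac12\log k)$. Also $h_c$ is the product of the reflections in $a-b$ and $ca-b$, whose norms are $2$ and $2c$. Hence $\mathrm{sn}(\gamma)=c$ in $\Q_p^\times/\Q_p^{\times2}$.

Thus $\mathrm{sn}(\gamma)$ is positive and has even valuation everywhere, so it is trivial. Then $c$ is a square in $\Q_2$ and in $\Q_3$, that is, $c\equiv1\bmod 24$.

By Minkowski's lemma, an integer matrix of finite order which is congruent to $1$ modulo $3$ is the identity. So $\Gamma_N$ is torsion-free. Taking adjoints, $\gamma\equiv1\bmod24$ also on $\cL^*$, and hence on $X_w$ if $\gamma w=w$. The same lemma shows that such a $\gamma$ acts trivially on $X_w$, which means that it is a translation. \done

In the rest of this section and in Section 7, $\Gamma=\Gamma_N$, and $\ga,\gb$ are the cusps of $a,b$. They are distinct, as one sees modulo $N$.

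\subsection{Classes Attached to Hyperplanes}

Let $X$ be a Euclidean lattice. Call a non-zero $r\in X$ \emph{reduced} if $|(r,x)|\leq(x,x)$ for all $x\in X$. There are finitely many reduced vectors, since their products with a basis are bounded. They generate $X$: a non-zero $r$ which is not reduced has $(r,x)>(x,x)$ for some $x$, and is then the sum of the shorter vectors $x$ and $r-x$. Call a vector \emph{short} if it is a non-zero sum of at most three reduced vectors.

\begin{lem}\label{wall}
To each $e\in\cL^*$ with $(e,e)>0$ one can attach $\theta^e\in\mathrm{Hom}(\Gamma,\R)$ such that, for every cusp vector $w$,

\noindent
{\rm (1)} $\theta^e_w=0$ if no vector of $\Gamma e$ is orthogonal to $w$;

\noindent
{\rm (2)} $\theta^e_w$ is a positive multiple of $\bar e$ if $e\in\cM_w$ and $\bar e$ is short in $X_w$.
\end{lem}

\pf The hyperplanes $f^\perp$ with $f\in\Gamma e$ form a locally finite family in $\Hy^n$, because $(f,f)+2(f,z)^2$ is positive definite in $f$. So
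\[
\delta(z,z')=\frac12\sum_{f\in\Gamma e}\bigl(\mathrm{sgn}(f,z')-\mathrm{sgn}(f,z)\bigr)
\]
is a finite sum. It is $\Gamma$-invariant, and $\delta(z,z')+\delta(z',z'')=\delta(z,z'')$. Hence $\theta^e(\gamma)=\delta(z,\gamma z)$ is independent of $z$ and is a homomorphism.

For $z\in f^\perp\cap\Hy^n$, the Cauchy--Schwarz inequality in $z^\perp$ gives $|(f,w)|\leq|e|\,|(z,w)|$. As $(f,w)$ is an integer, only hyperplanes with $f\perp w$ meet the horoball $|(z,w)|<1/|e|$. Taking $z$ in this horoball proves (1).

For (2), let $f\in\Gamma e\cap w^\perp$. Then $|\bar f|=|\bar e|$ and $\bar f=\bar e+24x$ with $x\in X_w$. Thus $(\bar e,x)=-12(x,x)$. But $|(\bar e,x)|\leq3(x,x)$, so $\bar f=\bar e$. It follows that
\[
(f,n_w(\xi)z)=(f,z)+|(z,w)|\,(\bar e,\xi).
\]
For $n_w(\xi)\in\Gamma$, the value $\theta^e(n_w(\xi))$ therefore counts, with sign, the numbers $-(f,z)/|(z,w)|$ between $0$ and $(\bar e,\xi)$. These numbers form a non-empty discrete set, and each such $(\bar e,\xi)$ is a period of it. The count is $(\bar e,\xi)$ times the density of the set. \done

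\subsection{Admissibility}

Say that a cusp vector $w$ has \emph{type $a$} if $w\equiv ca\bmod N\cL$ for a unit $c$ modulo $N$. Type $b$ is defined in the same way. No vector has both types.

\begin{lem}\label{far}
If $w$ is not of type $a$, then $\theta\mapsto\theta_w$ is surjective on $V$. If $w$ is of neither type, then some $\theta\in V$ has $\theta_\gb=0$ and $\theta_w\neq0$.
\end{lem}

\pf Let $\mathcal A$ and $\mathcal B$ be the subgroups of $\cM_w$ defined by $(e,a)\equiv0$ and $(e,b)\equiv0\bmod N$ respectively. If $\mathcal A=\cM_w$, then $a\in\Z w+N\cL$, so $w$ has type $a$. For $\gamma\in\Gamma$, the number $(\gamma e,a)$ is congruent modulo $N$ to a unit times $(e,a)$. So $\theta^e_\ga=0$ for $e\notin\mathcal A$, by Lemma \ref{wall}(1). The same remarks apply to $\mathcal B$.

The set $\mathcal G$ of all $e\in\cM_w$ with $\bar e$ reduced generates $\cM_w$. If $w$ is not of type $a$, choose $e_1\in\mathcal G\setminus\mathcal A$. For each $e\in\mathcal G$ with $\bar e\notin\R\bar e_1$, one of $e$ and $e+e_1$ lies outside $\mathcal A$. By Lemma \ref{wall}(2), the image of $V$ contains $\bar e_1$ and all these $\bar e$. This proves surjectivity.

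If $w$ is not of type $b$ either, choose also $e_2\in\mathcal G\setminus\mathcal B$. We need some $e\notin\mathcal A\cup\mathcal B$ with $\bar e$ short. If neither $e_1$ nor $e_2$ will do, then $e_1\in\mathcal B$ and $e_2\in\mathcal A$. In that case both vectors $e_1\pm e_2$ lie outside $\mathcal A\cup\mathcal B$, and one of them has non-zero image. \done

The remaining cusps are treated by the next lemma, which is proved in Section 7. It is the reason for including the elements $h_c$ in the definition of $\Gamma_N$.

\begin{lem}\label{near}
Let $N$ be sufficiently large in terms of $L$. Let $w\notin\Gamma a\cup\Gamma b$ be of type $a$ or $b$. Then $\theta\mapsto\theta_w$ has rank at least two on $\{\theta\in V:\theta_\gb=0\}$.
\end{lem}

\begin{prop}\label{adm}
For all sufficiently large multiples $N$ of $24\det L$, the pair $(\ga,\gb)$ is admissible for $\Gamma_N$.
\end{prop}

\pf Conditions (i) and (ii) follow from Lemmas \ref{far} and \ref{near}. Lemma \ref{far} also shows that $\theta_\gb$ takes every value on $V$.

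In \eqref{dirichlet} we have $\ell(\gamma)=\ell(1)+\log|(b,\gamma a)|$, and $(b,\gamma a)$ is a negative integer. Suppose that it is $-1$. Since $\gamma a$ is isotropic and of type $a$,
\[
\gamma a=a+\xi+\tfrac12(\xi,\xi)\,b=n_b(\xi)a\qquad\text{with}\ \xi\in NL .
\]
Here $n_b(\xi)\in\Gamma_\gb$, so $\gamma\in\Gamma_\gb\Gamma_\ga$. Thus $\ell$ attains its minimum on only one double coset. Consequently $e^{s\ell(1)}D(s,\theta)\to1$ as $s\to\infty$, and (iii) holds. \done

The translations of $\Gamma_N$ at $a$ are the $n_a(\xi)$ with $\xi\in NL$, so the covolume of $\Gamma_N$ tends to infinity with $N$. The Theorem of the Introduction now follows from Proposition \ref{adm} and Theorem \ref{crit}.

\bigskip
\noindent
{\it Remark.} Theorem \ref{crit} also applies to the complement of a closed chain of $k\geq6$ circles in $S^3$. These manifolds are hyperbolic, and all but finitely many of them are non-arithmetic \cite[\S5]{NR}. A class $\theta$ is given by its values $t_i$ $(i\in\Z/k\Z)$ on the meridians. Its value on the $i$-th longitude is $\pm t_{i-1}\pm t_{i+1}$. Take the cusps $0$ and $3$ as $\ga$ and $\gb$. Then $V$ is defined by $t_0=0$ and $t_{k-1}=\pm t_1$, and $\theta_\gb=0$ adds the equations $t_3=0$ and $t_4=\pm t_2$. Conditions (i) and (ii) can be read off. For (iii), every $-m$ is the restriction of an integral class $\theta\in V$; then $\chi_\theta=1$ and $D(s,\theta)>0$.

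\section{Proof of Theorem \ref{crit}. Preliminaries}

We begin with two general facts.

\begin{lem}\label{fred}
Let $T(z)$ be a holomorphic family of Fredholm operators between Hilbert spaces, defined near $z_0\in\C^k$. On some ball about $z_0$ there are a holomorphic function $g\not\equiv0$ and holomorphic vectors $x_1(z),\dots,x_r(z)\in\ker T(z)$, with $r\geq0$, which form a basis of $\ker T(z)$ whenever $g(z)\neq0$.
\end{lem}

\pf Write $T$ in blocks $T_{ij}$, where the index $0$ refers to the kernel and cokernel of $T(z_0)$. Then $T_{11}$ is invertible near $z_0$. The map $x\mapsto x-T_{11}^{-1}T_{10}x$ identifies the kernel of the finite matrix $T_{00}-T_{01}T_{11}^{-1}T_{10}$ with $\ker T$. Take for $g$ a largest minor of this matrix which is not identically zero ($g=1$ if there is none), and use Cramer's rule. \done

On a connected parameter domain, $r$ does not depend on $z_0$. Injectivity is an open condition for Fredholm operators. So $r=0$ as soon as one member of the family is injective.

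The function $K_\nu(e^\zeta)$ is entire in $(\nu^2,\zeta)$. Hence so is
\[
\mathbf k(\lambda,\zeta)=\Bigl(K_\nu(e^\zeta),\ \rho K_\nu(e^\zeta)+\frac{\partial}{\partial\zeta}K_\nu(e^\zeta)\Bigr),\qquad\lambda=\rho^2-\nu^2 .
\]
For $\kappa>0$, the vector $\mathbf k(\lambda,\log\kappa)$ consists of the value and derivative of $y^\rho K_\nu(\kappa y)$ at $y=1$.

\begin{lem}\label{bessel}
For every integer $j$,
\[
\det\bigl(\mathbf k(\lambda,\zeta),\,\mathbf k(\lambda,\zeta+j\pi i)\bigr)=-\pi i\,\frac{\sin j\pi\nu}{\sin\pi\nu},
\]
where the quotient is taken as a limit if $\nu\in\Z$.
\end{lem}

\pf This follows from the formulas \cite[10.34.2, 10.28.2]{NIST}
\[
K_\nu(ze^{j\pi i})=e^{-j\pi i\nu}K_\nu(z)-\pi i\,\frac{\sin j\pi\nu}{\sin\pi\nu}I_\nu(z),\qquad K_\nu I_\nu'-K_\nu'I_\nu=\frac1z .
\]
\done

From now on $(\ga,\gb)$ is any admissible pair. Let $o=(\ga,0)$, so that $\kappa_o=0$ on $V$. For a mode $p\neq o$ put $\Sigma_p=\{\theta\in V:\kappa_p(\theta)=0\}$. By (i), this is empty or an affine subspace of codimension at least two. These subspaces form a locally finite family. Hence
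\[
U=V\setminus\bigcup_{p\neq o}\Sigma_p
\]
is open, dense and of full measure.

For a mode $\mu$ at $\gb$, call a cusp form $f$ a \emph{$\mu$-form} if $f_\mu\neq0$. Let $Z_\mu$ be the set of $\theta\in U$ which have a $\mu$-form. Laplace eigenfunctions on $\Hy^n$ are real analytic, so a cusp form cannot vanish on $C_\gb$. Every cusp form is therefore a $\mu$-form for some $\mu$.

For $k\geq1$, consider the $\theta\in U$ which have a cusp form with
\[
\|f\|_{L^2}=1,\qquad\lambda\leq k,\qquad\int_1^2|f_\mu|^2dy\geq1/k .
\]
This set is closed in $U$. Indeed, along a sequence converging in $U$, such forms are bounded in $\cF_{\{o\}}$ by Lemma \ref{trunc}. A subsequence converges weakly there and strongly in $L^2$, and all the conditions pass to the limit. So $Z_\mu$ is a countable union of closed subsets of $U$. It is measurable, and it is meagre if it is null. Theorem \ref{crit} is thus reduced to the following.

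\begin{thm}\label{null}
For every mode $\mu$ at $\gb$, the set $Z_\mu$ has measure zero.
\end{thm}

Fix $\mu$. For $p\neq o,\mu$, the set $\Sigma_p\cap\Sigma_\mu$ is empty or a proper affine subspace of $\Sigma_\mu$, by (ii). Also $D(s,\cdot)$ is continuous on $\Sigma_\mu$. By (iii) we may therefore fix $\theta^0$ and $s>2\rho$ with
\begin{equation}\label{base}
\theta^0\in\Sigma_\mu,\qquad\theta^0\notin\Sigma_p\quad(p\neq o,\mu),\qquad D(s,\theta^0)\neq0 .
\end{equation}

Put $S=\{o,\mu\}$, and let $\cF_S^*$ be the antidual of $\cF_S$. Define
\[
\begin{aligned}
T(\theta,\lambda):\cF_S\oplus\C&\longrightarrow\cF_S^*\oplus\C,\\
(u,\eta)&\longmapsto\Bigl(\phi\mapsto(q_\theta-\lambda)(u,\phi)-\eta\,\overline{\phi_\mu(1)},\ \ u_o(1)\Bigr),
\end{aligned}
\]
and put $\Psi(u,\eta)=(u_\mu(1),\eta)\in\C^2$. The operator $T$ is a polynomial in $(\theta,\lambda)$, so it extends to complex values. By Lemma \ref{trunc}(1) it is Fredholm for all $\lambda\in\C$ and all complex $\theta$ near $\theta^0$.

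For real $\theta$ near $\theta^0$, Lemma \ref{trunc}(2) identifies $\ker T(\theta,\lambda)$ with the space of solutions of
\[
\Delta_\theta f=\lambda f,\qquad\Pi_Sf\in L^2(M),\qquad f_o=0 .
\]
Then $\Psi$ becomes $f\mapsto(f_\mu(1),f_\mu'(1))$. No condition is imposed on the growth of $f_\mu$.

\begin{lem}\label{key}
{\rm (1)} If $\theta\in U$ is near $\theta^0$ and has a $\mu$-form with eigenvalue $\lambda$, then $\Psi(\ker T(\theta,\lambda))$ is the line spanned by $\mathbf k(\lambda,\log\kappa_\mu(\theta))$.

\noindent
{\rm (2)} $T(\theta^0,\lambda)$ is injective for all $\lambda$ outside a discrete subset of $\C$.
\end{lem}

\pf (1) The $\mu$-form shows that the image contains this line. If $(u,\eta)$ is in the kernel, then taking $\phi=u$ shows that $\eta\,\overline{u_\mu(1)}$ is real. So the image is not all of $\C^2$.

(2) By Lemma \ref{fred} it is enough to treat the single value $\lambda=s(2\rho-s)<0$. Let $f$ be in the kernel. Let $E$ be the Eisenstein series of \S2.2 for $\theta^0$, viewed as a function on $M$. Its constant terms at $\gb$ and $\ga$ become the coefficients $E_\mu$ and $E_o$. Both $f_\mu$ and $E_\mu$ are combinations of $y^s$ and $y^{2\rho-s}$, and $y^s$ does occur in $E_\mu$. So $f-\alpha E\in L^2(M)$ for some $\alpha\in\C$. Since $\Delta_{\theta^0}\geq0$, we get $f=\alpha E$. But $f_o=0$, whereas $E_o\neq0$ by \eqref{base}. Hence $f=0$. \done

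\section{Proof of Theorem \ref{crit}: first step}

In this section we follow cusp forms along a ray towards $\theta^0$. Call a unit vector $v\in V$ \emph{regular} if $\theta^t=\theta^0+tv$ lies in $U$ for all $t>0$. Almost every $v$ is regular, because each $\Sigma_p$ and the point $\theta^0$ lie together in an affine hyperplane. Fix a regular $v$. Then
\[
\kappa_\mu(\theta^t)=\sigma t,\qquad\sigma=2\pi|v_\gb|>0 .
\]

For $t>0$, let $P_t$ be the self-adjoint operator in $\Pi_{\{o\}}L^2(M)$ defined by the form $q_{\theta^t}$ on $\cF_{\{o\}}$. By Lemma \ref{trunc} it has compact resolvent, and the cusp forms for $\theta^t$ are exactly its eigenfunctions with $u_o(1)=0$.

The form domain does not depend on $t$, so the $P_t$ form a holomorphic family of type (B). By the theorem of Rellich and Kato \cite[Ch.~VII, Theorem 3.9 and Remark 4.22]{K}, there is an orthonormal basis of eigenfunctions $u_i(t)$, with eigenvalues $\lambda_i(t)$, all real analytic on $(0,\infty)$. The $u_i$ are also analytic with values in $\cF_{\{o\}}$, since $u_i=(\lambda_i+1)(q_{\theta^t}+1)^{-1}u_i$.

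We call the functions $\lambda_i$ the \emph{branches} of $v$. A branch $\lambda$ is \emph{persistent} if $\theta^t$ has a $\mu$-form with eigenvalue $\lambda(t)$ for all $t$ outside a discrete subset of $(0,\infty)$.

\begin{prop}\label{first}
{\rm (1)} If $v$ has no persistent branch, then $\theta^t\in Z_\mu$ for only countably many $t>0$.

\noindent
{\rm (2)} Every branch has a finite limit as $t\to0$.

\noindent
{\rm (3)} If $\lambda$ is a persistent branch, then there are an integer $j\geq1$ and a function $\tilde\lambda$, holomorphic near $0$, such that $\lambda(\tau^j)=\tilde\lambda(\tau)$ for small $\tau>0$.
\end{prop}

\subsection{Proof of (1)}

Two distinct branches agree only on a discrete set. After removing countably many $t$, each eigenspace of $P_t$ is therefore spanned by the finitely many $u_i(t)$ belonging to a single branch.

On the span belonging to a given branch, consider the two linear maps
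\[
u\mapsto u_o(1)\in\C,\qquad u\mapsto\bigl(u_o(1),\,u_\mu|_{(1,2)}\bigr)\in\C\oplus L^2(1,2).
\]
The span contains a $\mu$-form exactly when the second map has larger rank than the first. Both maps are analytic in $t$, so both ranks are constant outside a discrete set. If the branch is not persistent, the two constants are equal, and the span contains a $\mu$-form only for $t$ in that discrete set. There are countably many branches. \done

\subsection{Proof of (2)}

If $u$ is a normalized eigenfunction on the branch, then $\lambda'(t)=(\partial_tq_{\theta^t})(u,u)$. Let $0<t\leq1$. The part $M_0$ contributes
\[
2\,\mathrm{Re}\int_{M_0}\langle du+iA_{\theta^t}u,\,iA_vu\rangle=O(1+\lambda).
\]
In the ends we use \eqref{energy}. For $p\neq o,\mu$, the numbers $\kappa_p(\theta^t)$ have a common positive lower bound on $0\leq t\leq1$, by \eqref{base} and the regularity of $v$. Hence $|\partial_t\kappa_p^2|\leq C\kappa_p^2$, and these modes contribute $O(\lambda)$. The mode $o$ is absent from the end. The mode $\mu$ contributes a non-negative amount, since $\partial_t\kappa_\mu^2=2\sigma^2t$.

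Altogether $\lambda'\geq-C(1+\lambda)$ for some $C$. So the positive function $e^{Ct}(1+\lambda(t))$ is non-decreasing on $(0,1]$, and it has a finite limit at $0$. \done

\subsection{Proof of (3)}

Let $\lambda_0$ be the limit given by (2). Apply Lemma \ref{fred} to the family $T(\theta^0+tv,\lambda)$ at $(t,\lambda)=(0,\lambda_0)$. By Lemma \ref{key}(2) we have $r=0$. So the kernel is zero wherever $g(t,\lambda)\neq0$. By persistence and continuity,
\[
g(t,\lambda(t))=0\qquad\text{for all small }t>0 .
\]
After dividing $g$ by a power of $t$, we may assume that $g(0,\cdot)\not\equiv0$. By the theorems of Weierstrass and Puiseux, there is $j\geq1$ such that the zeros of $g(\tau^j,\cdot)$ near $\lambda_0$ are given by finitely many holomorphic functions of $\tau$. The function $\lambda(\tau^j)$ is real analytic on a small interval $(0,\varepsilon)$, and at each point it agrees with one of them. Hence it agrees with one of them throughout. \done

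\section{Proof of Theorem \ref{crit}: second step}

\subsection{Proof of Theorem \ref{null}}

Let $\mathcal R$ be the countable set $\{\rho^2-\nu^2:\nu\in\Q\}$. We shall prove two assertions.

\begin{prop}\label{const}
Every persistent branch is constant, with value in $\mathcal R$.
\end{prop}

\begin{prop}\label{flat}
For each $\lambda_0\in\R$ there is a ball $B\subset V$ about $\theta^0$ in which almost no $\theta$ has a $\mu$-form with eigenvalue $\lambda_0$.
\end{prop}

Use polar coordinates about $\theta^0$. By Proposition \ref{flat} and Fubini's theorem, the regular $v$ for which a given constant $\lambda_0$ is a persistent branch form a null set. Since $\mathcal R$ is countable, Proposition \ref{const} shows that almost every $v$ has no persistent branch. By Proposition \ref{first}(1), almost every ray from $\theta^0$ then meets the measurable set $Z_\mu$ in a countable set. So $Z_\mu$ is null. This proves Theorem \ref{null}, and with it Theorem \ref{crit}. \done

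\subsection{Proof of Proposition \ref{const}}

Take $j$ and $\tilde\lambda$ from Proposition \ref{first}(3). Apply Lemma \ref{fred} to $T(\theta^0+\tau^jv,\tilde\lambda(\tau))$ at $\tau=0$. By persistence and Lemma \ref{key}(1), one of the holomorphic functions $\Psi(x_i(\tau))$ is not identically zero. Call it $\psi(\tau)$.

The function
\[
\zeta\longmapsto\det\Bigl(\psi(e^\zeta),\ \mathbf k\bigl(\tilde\lambda(e^\zeta),\,j\zeta+\log\sigma\bigr)\Bigr)
\]
is holomorphic in a left half-plane. By Lemma \ref{key}(1) it vanishes at all real points of this half-plane outside a discrete set. So it vanishes identically.

Replace $\zeta$ by $\zeta+2\pi i$. This changes neither $\psi(e^\zeta)$ nor $\tilde\lambda(e^\zeta)$. Whenever $\psi(e^\zeta)\neq0$, the two vectors
\[
\mathbf k\bigl(\tilde\lambda(e^\zeta),\,j\zeta+\log\sigma\bigr),\qquad\mathbf k\bigl(\tilde\lambda(e^\zeta),\,j\zeta+\log\sigma+2j\pi i\bigr)
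\]
are therefore both multiples of $\psi(e^\zeta)$. Lemma \ref{bessel} gives $2j\nu\in\Z$, where $\tilde\lambda(e^\zeta)=\rho^2-\nu^2$. Thus $\tilde\lambda$ maps a punctured disc into the countable set $\mathcal R$, and it is constant. By analyticity $\lambda$ is the same constant on $(0,\infty)$. \done

\subsection{Proof of Proposition \ref{flat}}

Apply Lemma \ref{fred} to $T(\theta,\lambda_0)$ at $\theta^0$, and let $B$ be a small real ball about $\theta^0$. The zeros of $g$ in $B$ form a null set. If all the functions $\Psi(x_i(\theta))$ vanish identically, the assertion follows from Lemma \ref{key}(1). Otherwise let $\psi\not\equiv0$ be one of them, and put
\[
J(\theta)=\det\bigl(\psi(\theta),\,\mathbf k(\lambda_0,\log\kappa_\mu(\theta))\bigr)\qquad(\theta\in B\setminus\Sigma_\mu).
\]
By Lemma \ref{key}(1), $J$ vanishes at each $\theta\in B\cap U$ which has a $\mu$-form with eigenvalue $\lambda_0$. The function $J$ is real analytic. Its domain is connected, because $\Sigma_\mu$ has codimension at least two. So it suffices to show that $J\not\equiv0$.

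Suppose that $J\equiv0$. Choose $v$ such that $\sigma=2\pi|v_\gb|>0$ and $\psi(\theta^0+tv)\not\equiv0$. Then
\[
\det\bigl(\psi(\theta^0\pm e^\zeta v),\,\mathbf k(\lambda_0,\zeta+\log\sigma)\bigr)=0
\]
holds with both signs, first for large negative $\zeta$ and then in a left half-plane. Replace $\zeta$ by $\zeta+\pi i$ in the identity with the plus sign. We find that $\psi(\theta^0-e^\zeta v)$ is a multiple of each of
\[
\mathbf k(\lambda_0,\zeta+\log\sigma),\qquad\mathbf k(\lambda_0,\zeta+\log\sigma+\pi i).
\]
By Lemma \ref{bessel} with $j=1$, these two vectors have determinant $-\pi i$. Hence $\psi(\theta^0-e^\zeta v)\equiv0$, contrary to the choice of $v$. \done

\section{Proof of Lemma \ref{near}}

We return to the notation of Section 3. The definition of $\Gamma=\Gamma_N$ is symmetric in $a$ and $b$, so we may assume that $w\equiv ca\bmod N\cL$. Choose $c'\in\Z$ with $cc'\equiv1\bmod N$.

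First we split off a hyperbolic plane containing $w$. Since $w$ is primitive, the positive generator of $(w,\cL)$ divides $\det L$, and hence $N$. It also divides $(w,b)\equiv-c$, so it is $1$. We can therefore find $z\in c'b+N\cL$ with $(w,z)=-1$. As $\cL$ is even, $\frac12(z,z)\in N\Z$. The vector $w'=z+\frac12(z,z)w$ satisfies
\[
(w',w')=0,\qquad(w,w')=-1,\qquad w'\equiv c'b\bmod N\cL .
\]
So $\cL=(\Z w\oplus\Z w')\oplus L'$, where $L'$ is even and positive definite with $\det L'=\det L$. Its dual $X=L'^*$ lies in $\cM_w$ and projects isometrically onto $X_w$. There are only finitely many possibilities for the isometry class of $X$, independently of $N$ and $w$. Below, ``bounded'' means bounded in terms of $L$ alone.

Let $\mathrm{pr}:\cL^*\to L^*$ be the orthogonal projection. Say that $x\in X$ is \emph{matched} by $x'\in L^*$ if
\[
|x'|=|x|,\qquad x'\equiv\mathrm{pr}(x)\bmod NL^* .
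\]
Suppose that $\gamma x$ is orthogonal to $a$ or to $b$ for some $\gamma\in\Gamma$. Then $x$ is matched by $\mathrm{pr}(\gamma x)$. Indeed, the component of $\gamma x$ in $\Z a\oplus\Z b$ is isotropic, and $(\gamma x,l)=(x,\gamma^{-1}l)\equiv(x,l)\bmod N$ for $l\in L$.

By Lemma \ref{wall}, an unmatched short vector $x$ therefore gives a class with $\theta^x_\ga=\theta^x_\gb=0$ whose restriction to $w$ is a positive multiple of $\bar x$. So the lemma holds unless all unmatched short vectors lie on one line $\Omega$ through the origin. We assume that they do, and show that $w\in\Gamma a$.

Fix a reduced vector $r_1\notin\Omega$; it exists because $n-1\geq2$. For each reduced $r\notin\Omega$, let $\iota(r)$ be a match of $r$. For each reduced $r\in\Omega$, let $\iota(r)$ be a match of $r+r_1$ minus $\iota(r_1)$. In both cases $\iota(r)$ is bounded and congruent to $\mathrm{pr}(r)$ modulo $NL^*$.

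The integer relations among the reduced vectors are generated by relations with bounded coefficients. Each of these is sent by $\iota$ to a bounded vector of $NL^*$, which is zero for large $N$. So $\iota$ extends to a homomorphism
\[
\iota:X\to L^*,\qquad\iota(x)\equiv\mathrm{pr}(x)\bmod NL^* .
\]
For the same reason, any match of a short vector $x$ equals $\iota(x)$. Hence the quadratic form $Q(x)=|\iota(x)|^2-|x|^2$ vanishes on the short vectors outside $\Omega$. If $x\in\Omega$ is a sum of at most two reduced vectors, then
\[
2Q(x)=Q(x+r_1)+Q(x-r_1)-2Q(r_1)=0 .
\]
Thus $Q$ vanishes on a generating set of $X$ and on all its pairwise sums, so $Q=0$. As $X$ and $L^*$ have the same determinant, $\iota$ is an isometry of $X$ onto $L^*$.

Define an isometry $\gamma$ by $\gamma a=w$, $\gamma b=w'$ and $\gamma|_{L^*}=\iota^{-1}$. It preserves $\cL^*$, and hence $\cL$. It preserves $\Hy^n$, because $a$ and $w$ are both cusp vectors. For $l\in L$ and $x\in X$ we have, modulo $N$,
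\[
\begin{gathered}
(\gamma l-l,w)=-(l,w)\equiv0,\qquad(\gamma l-l,w')=-(l,w')\equiv0,\\
(\gamma l-l,x)=(l,\iota(x)-\mathrm{pr}(x))\equiv0 .
\end{gathered}
\]
Since $w$, $w'$ and $X$ generate $\cL^*$, this says that $\gamma l\equiv l\bmod N\cL$. So $\gamma\equiv h_c\bmod N$, and in particular $\det\gamma=1$. Therefore $\gamma\in\Gamma$ and $w=\gamma a\in\Gamma a$, contrary to the hypothesis. \done

\end{document}
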